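\documentclass[preprint,aps,pre]{revtex4}
\usepackage{amsmath,amssymb}

\begin{document}
\title{Can sample-to-sample noise be an exact order parameter?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
It has been proposed, on numerical and heuristic grounds, that the ferromagnetic phase of the random field Ising model can be located by its failure to self-average. We prove exact forms of this proposal for Gaussian fields, in any dimension and at any temperature and field strength. For every size and boundary condition, the third cumulant of the free energy is bounded above and below by powers of the ensemble variance of the magnetization. It follows that the free energy obeys a central limit theorem if and only if the magnetization self-averages. For symmetric boundary conditions, its skewness therefore survives exactly when there is long range order. With wired boundaries we obtain the non-Gaussian limit law, and show that the variance of the susceptibility, divided by its mean and by the volume, tends to two thirds of the squared spontaneous magnetization throughout the phase diagram.
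\end{abstract}
\maketitle

A measurement on a quenched random system is made on one sample, whereas the theory deals with an ensemble. The two agree when the sample behaves as a collection of many independent parts, and this can fail once correlations span the system \cite{dsy93,wd95,ah96}. Efrat and Schwartz \cite{es06} proposed to exploit the failure. Using real space renormalization of the three dimensional random field Ising model (RFIM), they found that the signal to noise ratio of a local quantity drops in the ordered phase, while that of the free energy shows no feature. Rigorous work has mostly established that self-averaging holds. Wehr and Aizenman showed that the variance of the free energy is of the order of the volume \cite{wa90}. Chatterjee proved that its fluctuations are Gaussian for plus or minus boundary conditions, and for arbitrary boundary spins in one and two dimensions \cite{c19}. He also proved that the overlap self-averages at almost all values of the parameters \cite{c15}. To our knowledge, no necessary and sufficient condition for Gaussian fluctuations has been given, nor a proof that the noise of a spin-flip symmetric quantity identifies the ordered phase. This article supplies both.

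We work with $N=L^d$ spins $s_i=\pm1$ in a cube, with Hamiltonian
\begin{equation}
{\cal H}=-J\sum_{<i,j>}s_is_j-\sum_i h_is_i ,\qquad J>0 .
\end{equation}
The $h_i$ are independent Gaussians of mean zero and variance $h^2>0$, and $\beta=1/k_BT$. The boundary condition may be periodic, free, any nonrandom configuration of exterior spins, or wired. Wired means that all exterior spins share one value, which is summed over, so that the partition function is $Z=Z^++Z^-$. Thermal and ensemble averages are written $\langle\ldots\rangle$ and $[\ldots]$. The ensemble standard deviation of a quantity $\alpha$ is $\sigma_\alpha$, and its signal to noise ratio is $\gamma_\alpha=|[\alpha]|/\sigma_\alpha$. Put
\begin{equation}
\begin{gathered}
u_i=\langle s_i\rangle,\qquad G_{ij}=\langle s_is_j\rangle-u_iu_j,\\
M=\frac1N\sum_i s_i,\qquad m=\langle M\rangle,\qquad \chi=\frac1N\sum_{i,j}G_{ij}.
\end{gathered}
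\end{equation}
The spontaneous magnetization $m_*$ is the limit of $[u_i]$ at the center of a growing cube with plus boundaries. It vanishes for $d\le2$ \cite{aw90}, and is positive for $d\ge3$ at low temperature and weak disorder \cite{i85,bk88,dz21,dlx22}.

We begin with the free energy, $F=-k_BT\ln Z$. Define
\begin{equation}
f=-\frac{F}{h\sqrt N},\qquad \kappa=[(f-[f])^3],\qquad X=\frac{\beta h[\chi]}{\sqrt N}.
\end{equation}
Our main result is that for every $d$, $L$, $T$, $h$ and boundary condition,
\begin{gather}
X^2\le\sigma_m^2\le\sqrt{8/\pi}\,X, \label{A}\\
\tfrac14X^3\le\kappa\le3X, \label{B}\\
d_{\rm TV}\Big(\frac{f-[f]}{\sigma_f},\,\zeta\Big)\le\frac{4\sigma_m}{\sigma_f^2},
\qquad \frac{a^2}{2}\le\sigma_f^2\le1 . \label{C}
\end{gather}
Here $d_{\rm TV}$ is the total variation distance, $\zeta$ is a standard Gaussian, and $a>0$ depends only on $d$, $\beta J$ and $\beta h$. The first inequality in (\ref{A}) is that of Schwartz and Soffer \cite{ss85}, and the second is a converse to it. (The upper bound of Itoi and Sakamoto \cite{is20} involves the second moment of $G$ instead.) The sign of $\kappa$ follows from convexity results of Panchenko and Chen \cite{p04,ch23}. What (\ref{B}) adds is its size, and together with (\ref{A}) it gives
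\begin{equation}
\tfrac14(\pi/8)^{3/2}\,\sigma_m^6\le\kappa\le3\sigma_m . \label{skew}
\end{equation}
We shall deduce that at fixed $T$ and $h$, along any sequence of growing sizes and of boundary conditions,
\begin{equation}
\sigma_m\to0\iff[\chi]=o(\sqrt N)\iff\kappa\to0\iff F\text{ is asymptotically Gaussian}. \label{equiv}
\end{equation}

For periodic, free or wired boundaries $[m]=0$, so $\sigma_m^2=[\langle M^2\rangle]-[\chi]/N$. The last term is at most $1/(\beta h\sqrt N)$ by (\ref{A}). Thus \emph{the skewness of the free energy tends to zero if and only if there is no long range order}, that is, if and only if $[\langle M^2\rangle]\to0$. The width of the distribution of $F$ is of order $\sqrt N$ in both phases, in agreement with Ref.~\cite{es06}, and it is the shape that detects the transition. In the geometry of that work (periodic, $L=2^n$), we verify below that for $d\ge3$ and small enough $k_BT/J$ and $h/J$,
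\begin{equation}
[\langle M^2\rangle]\ge\tfrac12\quad\text{for all } L\ge4. \label{per}
\end{equation}
The central limit theorem is therefore false there.

For wired boundaries the criterion can be stated in terms of $m_*$ itself, and the limit law can be found. For all $d$, $T$ and $h$,
\begin{equation}
\sigma_m\to m_*,\qquad
f-[f]\to b_0\zeta_0+b\big(|\zeta|-\sqrt{2/\pi}\big),\qquad m_*^2\le b^2\le m_* . \label{law}
\end{equation}
The second limit is in distribution, $\zeta_0$ and $\zeta$ are independent standard Gaussians, and the constants $b_0$ and $b$ are given in Eq.~(\ref{bb}). In particular $\kappa\to\sqrt{2/\pi}\,(4/\pi-1)b^3$, which is nonzero exactly when $m_*>0$.

The noise in the susceptibility gives the value of $m_*$. Let
\begin{equation}
R=\frac{\sigma_\chi^2}{N[\chi]}=\frac{[\chi]}{N\gamma_\chi^2}.
\end{equation}
Then, again for all $d$, $T$ and $h$,
\begin{equation}
\limsup_{L\to\infty}R\le\tfrac23m_*^2\ \ \text{(any boundary)},\qquad
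\lim_{L\to\infty}R=\tfrac23m_*^2\ \ \text{(wired)}. \label{R}
\end{equation}
For wired boundaries and $m_*>0$ we have, moreover,
\begin{equation}
[\chi]\simeq\sqrt{\frac2\pi}\,\frac{m_*^2}{\beta hb}\,\sqrt N,\qquad
\gamma_\chi^2\simeq\frac{3}{\sqrt{2\pi}\,\beta hb\sqrt N}, \label{chi}
\end{equation}
where $\simeq$ means that the ratio tends to one. The underlying picture, in which $[\chi]$ is dominated by rare samples with two nearly degenerate states, is familiar from scaling arguments \cite{dsy93,f86,vbl08}. Competition between two states is also known to govern the fluctuations of the mean field model \cite{ap88}. Here the picture is proved for the short range model, wherever $m_*>0$.

There remain the bounded local quantities on which Ref.~\cite{es06} relied. For a finite set $K$ of sites let $O_K=N^{-1}\sum_i\langle\prod_{k\in i+K}s_k\rangle$, and let $\Gamma_S(\vec r)=N^{-1}\sum_iG_{i,i+\vec r}$. The sums run over the translates that fit in the system. For any boundary condition,
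\begin{equation}
\sigma_{O_K}\le|K|\,\sigma_m,\qquad \sigma_{\Gamma_S(\vec r)}\le4\sigma_m . \label{loc}
\end{equation}
All these quantities thus self-average whenever the conditions (\ref{equiv}) hold. A particular one, however, need not become noisy when they fail. With wired boundaries we show that
\begin{equation}
\gamma_{\Gamma_S(0)}\to\infty\quad\text{in both phases}. \label{Gam}
\end{equation}
(For free boundaries and almost all parameters this follows from Ref.~\cite{c15}.) Hence the estimate $\gamma\sim(N/\xi^d)^{1/2}$ of Ref.~\cite{es06}, with a correlation length $\xi\sim L$ in the ordered phase, cannot hold for every bounded quantity. Their numerical data concern an average over eight sites, and are not contradicted.

We turn to the proofs. Let $z_i=h_i/h$ and $\partial_i=\partial/\partial z_i$. Let $e=(1,\ldots,1)/\sqrt N$, write $\partial_e$ for the derivative along $e$, and put $g=e\cdot z$ and $\lambda=\beta h\sqrt N$. The gradient $v$ and Hessian $A$ of $f$ are
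\begin{equation}
v_i=\frac{u_i}{\sqrt N},\qquad A_{ij}=\frac{\beta h}{\sqrt N}\,G_{ij}.
\end{equation}
Hence $m=\partial_ef$, $\nabla m=Ae$ and $X=[e\cdot Ae]=[gm]$, the last by Gaussian integration by parts. Three properties will be used. First, $|v_i|\le e_i$. Second, $A$ is positive semidefinite, being proportional to a covariance matrix. Third, $A_{ij}\ge0$. This is a case of the FKG inequality \cite{fkg71}, which says that increasing functions of the spins are positively correlated in every sample. Its usefulness for the RFIM was stressed in Refs.~\cite{krz10,c15}. At fixed $N$ all derivatives of $f$ are bounded, which justifies the manipulations below.

As in Refs.~\cite{ch23,e18}, we regard $z$ as the endpoint $B_1$ of a standard $N$ dimensional Brownian motion. For a function $\phi(z)$, let $\phi_t$ be its conditional average given the path up to time $t$. This is the average of $\phi(B_t+\sqrt{1-t}\,z')$ over an independent copy $z'$ of $z$. It\^o's formula gives $d\phi_t=(\nabla\phi)_t\cdot dB_t$, and therefore
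\begin{equation}
{\rm Cov}(\phi,\psi)=\int_0^1[(\nabla\phi)_t\cdot(\nabla\psi)_t]\,dt=[U_\phi\cdot\nabla\psi],
\qquad U_\phi=\int_0^1(\nabla\phi)_t\,dt . \label{cov}
\end{equation}
An immediate consequence is a comparison principle, of the type introduced by Newman \cite{n80}, for functions of any finite set of independent Gaussians:
\begin{equation}
|\partial_j\phi|\le\partial_j\psi\ \text{ for all } j\quad\Longrightarrow\quad\sigma_\phi\le\sigma_\psi . \label{comp}
\end{equation}

To prove (\ref{A}), write (\ref{cov}) for $\phi=\psi=m$ as
\begin{equation}
\sigma_m^2=\int_0^1w(t)\,dt,\qquad w(t)=[\,|A_te|^2]\ge[e\cdot A_te]^2=X^2 . \label{w}
\end{equation}
This is the lower bound. For a unit vector $x$, integration by parts in $z'$ shows that $x\cdot A_tx$ is the $z'$ average of $(1-t)^{-1/2}(x\cdot z')(x\cdot v)$. Since $|v|\le1$, the eigenvalues of $A_t$ lie between $0$ and $\rho_t=\sqrt{2/\pi}\,(1-t)^{-1/2}$. Then $A_t^2\le\rho_tA_t$ as quadratic forms, so $w(t)\le\rho_tX$. Integration over $t$ gives the upper bound.

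The proof of (\ref{B}) rests on an exact formula for $\kappa$. By It\^o's formula,
\begin{equation}
\kappa=3\int_0^1[(f_t-[f])\,|v_t|^2]\,dt .
\end{equation}
The function $|v_t|^2$ of $B_t$ has gradient $2A_tv_t$. By (\ref{cov}) on the interval $(0,t)$, the integrand equals $2\int_0^t[v_{t'}\cdot A_tv_t]\,dt'$. Both $v_{t'}$ and $v_t$ are determined at time $t$, so $A_t$ may be replaced by $A$. Symmetrizing in $t$ and $t'$, and writing $U=U_f$, we obtain
\begin{equation}
\kappa=3\,[U\cdot AU]. \label{kap}
\end{equation}
Since $|U_i|\le e_i$ and $A_{ij}\ge0$, we have $U\cdot AU\le e\cdot Ae$, and so $\kappa\le3X$.

For the lower bound we test (\ref{kap}) against a variable that depends on the path but is independent of the sample,
\begin{equation}
\eta=\int_0^1(1-2t)\,e\cdot dB_t .
\end{equation}
It is Gaussian, with $[\eta^2]=1/3$ and $[\eta B_t]=t(1-t)e$, and so it is indeed independent of $B_1$. Now $v_t$ is a function of $B_t$ with derivative $A_t$, while $A$ is a function of $B_1$. Integration by parts in $\eta$ therefore gives
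\begin{equation}
[\eta\,v_t\cdot Ae]=t(1-t)\,[A_te\cdot Ae]=t(1-t)\,w(t)\ge t(1-t)X^2 .
\end{equation}
Integrating over $t$ and applying the Cauchy-Schwarz inequality to the nonnegative form $A$, we find
\begin{equation}
\Big(\frac{X^2}{6}\Big)^2\le[\eta\,U\cdot Ae]^2\le[U\cdot AU]\,[\eta^2\,e\cdot Ae]=\frac\kappa3\cdot\frac X3 .
\end{equation}
Thus $\kappa\ge X^3/4$, which completes the proof of (\ref{B}).

Next we prove (\ref{C}). The bound $\sigma_f^2\le1$ follows from (\ref{cov}). For the lower bound, which is of the type found in Ref.~\cite{wa90}, write $u_i=\tanh\beta(h_i+y_i)$. The cavity field $y_i$ does not depend on $h_i$, and $|y_i|\le2dJ$. Hence
\begin{equation}
\beta h[G_{ii}]=[z_iu_i]\ge a\equiv\min_{|y|\le2dJ}[\zeta\tanh\beta(h\zeta+y)]>0. \label{a}
\end{equation}
The functions $(z_i^2-1)/\sqrt2$ are orthonormal, and $[(z_i^2-1)f]=[z_iu_i]/\sqrt N$. Bessel's inequality gives $\sigma_f^2\ge a^2/2$.

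For the distance we use Stein's lemma \cite{c09,np12}. It states that if $W$ has mean zero and unit variance, then $d_{\rm TV}(W,\zeta)$ is at most the supremum of $|[\theta'(W)-W\theta(W)]|$ over continuously differentiable $\theta$ with $|\theta'|\le2$. By (\ref{cov}),
\begin{equation}
[(f-[f])\,\theta(f)]=[\tau\,\theta'(f)],\qquad
\tau=U\cdot v=\int_0^1\frac1N\sum_iu_i\,(u_i)_t\,dt . \label{tau}
\end{equation}
In particular $[\tau]=\sigma_f^2$, and the distance in (\ref{C}) is at most $2\sigma_\tau/\sigma_f^2$. Regard the integrand of $\tau$ as a function of the independent Gaussian vectors $B_t$ and $B_1-B_t$. Both $u_i$ and $(u_i)_t$ are increasing in all these variables and bounded by one in absolute value. Each derivative of the integrand is therefore bounded in absolute value by the same derivative of $m+m_t$. By (\ref{comp}) its standard deviation is at most $\sigma_m+\sigma_{m_t}\le2\sigma_m$. Hence $\sigma_\tau\le2\sigma_m$, and (\ref{C}) follows.

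The first two equivalences in (\ref{equiv}) are now immediate, and (\ref{C}) shows that $\sigma_m\to0$ implies a Gaussian limit for $(f-[f])/\sigma_f$. Conversely, $|v|\le1$ and Gaussian concentration bound all moments of $f-[f]$ uniformly in $N$. A Gaussian limit therefore forces $\kappa\to0$.

The bounds (\ref{loc}) follow in the same way as that on $\sigma_\tau$. The two functions $\sum_{k\in K}s_k\pm\prod_{k\in K}s_k$ are increasing, so FKG gives $|\partial_j\langle\prod_{k\in K}s_k\rangle|\le\sum_{k\in K}\partial_ju_k$. Summing over translates, $|\partial_jO_K|\le|K|\partial_jm$. Likewise $|\partial_jG_{ik}|\le2\partial_j(u_i+u_k)$, so $|\partial_j\Gamma_S|\le4\partial_jm$. It remains only to apply (\ref{comp}).

To connect these results with $m_*$ we need two standard consequences of FKG. Superscripts $\pm$ will refer to plus and minus boundaries. As the cube grows, $u_i^+$ decreases and $u_i^-$ increases to limits $\hat u_i^+\ge\hat u_i^-$. These are translation covariant functions of the fields, with $\hat u_i^-(z)=-\hat u_i^+(-z)$ and $[\hat u_i^\pm]=\pm m_*$. For a site far from the boundary, $u_i^+$ lies between $\hat u_i^+$ and its value in a large fixed cube centered at $i$. This and the ergodic theorem give the first consequence,
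\begin{equation}
\frac1N\sum_i[\,|u_i^\pm-\hat u_i^\pm|\,]\to0,\qquad [(m^\pm\mp m_*)^2]\to0 . \label{erg}
\end{equation}
The second is that for any boundary condition and any $\epsilon>0$ there is an $\epsilon'>0$ such that, for large $L$,
\begin{equation}
[\langle{\bf 1}_{|M|>m_*+\epsilon}\rangle]\le2e^{-\epsilon'N}. \label{ld}
\end{equation}
To see this, pack the system with cubes of a large fixed side, separated from each other and from the boundary by corridors of unit width. Setting all other spins to $+1$ can only raise the probability that $M>m_*+\epsilon$. The cubes are then independent under the combined thermal and ensemble average, and by (\ref{erg}) the mean of $M$ is below $m_*+\epsilon/2$. Hoeffding's inequality bounds the upper tail, and the lower tail is treated in the same way. In particular, $m_*=0$ implies $\sigma_m\to0$ for every boundary condition.

We can now prove the inequality in (\ref{R}). Let $\Delta$ be the difference between the values of $M$ in two independent thermal copies of one sample, and let $c_4$ be the fourth thermal cumulant of $M$. Then
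\begin{equation}
\langle\Delta^2\rangle=2\chi/N,\qquad\langle\Delta^4\rangle=12(\chi/N)^2+2c_4 .
\end{equation}
Since $\lambda^3c_4=\partial_e^3m$, integration by parts gives $\lambda^3|[c_4]|=|[(g^3-3g)m]|\le\sqrt6$. By (\ref{ld}), $[\langle\Delta^4\rangle]\le4(m_*+\epsilon)^2[\langle\Delta^2\rangle]$ up to an exponentially small term. Therefore
\begin{equation}
[\chi^2]\le\tfrac23(m_*+\epsilon)^2N[\chi]+O(\sqrt N).
\end{equation}
By (\ref{a}) and $G_{ij}\ge0$ we have $[\chi]\ge a/(\beta h)$. Dividing by $N[\chi]$, and letting $L\to\infty$ and then $\epsilon\to0$, proves the inequality. When $m_*=0$ it also proves the equality.

For wired boundaries set $\bar f=(f^++f^-)/2$ and $D=(f^+-f^-)/2$. Then
\begin{equation}
f=\bar f+\lambda^{-1}\ln(2\cosh\lambda D)=\bar f+|D|+O(1/\lambda). \label{fw}
\end{equation}
We claim that $(f^+-[f^+],\,f^--[f^-],\,g)$ has a jointly Gaussian limit. Each of these three functions has a gradient of the form $u/\sqrt N$, with $u_i$ increasing and $|u_i|\le1$ (for $g$ take $u_i=1$). For any linear combination of them, the variable $\tau$ of (\ref{tau}) is a combination of terms $\int_0^1N^{-1}\sum_iu_i(u_i')_t\,dt$. By the argument following (\ref{tau}), such a term has standard deviation at most $\sigma_m+\sigma_{m'}$, which tends to zero by (\ref{erg}). Its mean converges, by (\ref{erg}) and translation invariance. A linear combination thus either has vanishing variance or has a Gaussian limit by Stein's lemma, and the claim follows.

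The symmetry $f^-(z)=f^+(-z)$ gives $[D]=0$ and ${\rm Cov}(\bar f,D)=0$. By (\ref{cov}), the limiting variances of $\bar f$ and $D$ are
\begin{equation}
b_0^2=\frac14\int_0^1[(\hat u_0^++\hat u_0^-)_t^2]\,dt,\qquad
b^2=\frac14\int_0^1[(\hat u_0^+-\hat u_0^-)_t^2]\,dt . \label{bb}
\end{equation}
The variable $(\hat u_0^+-\hat u_0^-)_t/2$ lies between $0$ and $1$ and has mean $m_*$, so $m_*^2\le b^2\le m_*$. Together with (\ref{fw}) and the uniform moment bounds, this proves the limit law in (\ref{law}).

Suppose now that $m_*>0$, so that $b>0$. Put $y=\tanh\lambda D$ and $\mu=\partial_eD=(m^+-m^-)/2$. The two values of the exterior spin have probabilities $(1\pm y)/2$. Since $D$ has a nondegenerate Gaussian limit, $y-{\rm sgn}\,D\to0$ in probability. Hence $m-m_*\,{\rm sgn}\,D\to0$ in mean square, and $\sigma_m\to m_*$. Also ${\rm Cov}(g,D)=[\mu]\to m_*$, so joint normality gives
\begin{equation}
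[g\,{\rm sgn}\,D]\to\sqrt{2/\pi}\;m_*/b . \label{gs}
\end{equation}
Conditioning on the exterior spin splits the susceptibility into two parts,
\begin{equation}
\chi=\chi_0+\chi_1,\qquad\chi_0=N\mu^2(1-y^2),\qquad\chi_1=\tfrac12(1+y)\chi^++\tfrac12(1-y)\chi^- .
\end{equation}
By (\ref{A}) and (\ref{erg}), $X^\pm\to0$, so $[\chi_1]=o(\sqrt N)$. Since $\chi\le N$, it follows that $[\chi^k]=[\chi_0^k]+o(N^{k-1/2})$ for $k=1,2$. Let $\Phi_1(y)=y$ and $\Phi_2(y)=y-y^3/3$. Using $\partial_ey=\lambda\mu(1-y^2)$ and integrating by parts,
\begin{equation}
\frac{\lambda[\chi_0^k]}{N^k}=[\mu^{2k-1}\partial_e\Phi_k(y)]
=[g\,\mu^{2k-1}\Phi_k(y)]-(2k-1)[\mu^{2k-2}\Phi_k(y)\,\partial_e\mu].
\end{equation}
The last term tends to zero, because $\partial_em^\pm\ge0$ implies $[|\partial_e\mu|]\le(X^++X^-)/2$. By (\ref{gs}) the preceding term tends to $\sqrt{2/\pi}\,\Phi_k(1)\,m_*^{2k}/b$. Since $\Phi_1(1)=1$ and $\Phi_2(1)=2/3$, this proves (\ref{chi}) and the equality in (\ref{R}).

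The same decomposition proves (\ref{Gam}). We have $\Gamma_S(0)=1-N^{-1}\sum_iu_i^2$, with $u_i=\frac12(1+y)u_i^++\frac12(1-y)u_i^-$. If $m_*>0$, then $|y|\to1$ in probability. If $m_*=0$, then $\hat u_i^+=\hat u_i^-$. In either case (\ref{erg}), the ergodic theorem and the symmetry $[(\hat u_0^+)^2]=[(\hat u_0^-)^2]$ show that $\Gamma_S(0)$ converges in mean square to the constant $1-[(\hat u_0^+)^2]$. This constant is positive by (\ref{a}).

It remains to check (\ref{per}). The argument is that of Ding and Zhuang \cite{dz21}, with the coarse graining of Fisher, Fr\"ohlich and Spencer \cite{ffs84}. We include it because the torus admits contours that wind around it. The letter $C$ denotes constants that depend only on $d$. Represent each broken bond (one joining opposite spins) by its dual plaquette. Call the connected components of these plaquettes contours, and call a contour short if it has fewer than $L/2$ plaquettes. A short contour cannot wind around the torus, so it bounds an interior. Flipping all these interiors in turn leaves exactly the long contours.

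Consequently, if $s_i\ne s_j$, then either $i$ or $j$ lies inside a short contour, or there is a long contour. In the first case let $Y$ be that interior. In the second let $Y$ be the set of minus sites after the flips. In both cases the set $\partial Y$ of bonds leaving $Y$ has some size $r\ge1$ and is entirely broken. Moreover, some lattice walk of at most $Cr$ steps from $i$ or $j$ visits all of $\partial Y$. In the second case this is because there are at most $2r/L$ long contours, each within $dL$ steps of $i$. Let ${\cal Y}_r$ be the family of all sets with $r$ boundary bonds that admit such a walk. Counting walks, and subsets of the bonds they meet, gives $|{\cal Y}_r|\le e^{Cr}$.

Let $F^Y$ be the free energy with the fields in $Y$ reversed. It equals $F$ if $Y$ is empty or the whole torus. Let ${\cal E}$ be the event that $|F^Y-F|\le Jr$ for all $r$ and all $Y\in{\cal Y}_r$. If $\partial Y$ is broken, reversing both spins and fields in $Y$ lowers the energy by $2Jr$ and preserves the field distribution. On ${\cal E}$ it changes $Z$ by a factor of at most $e^{\beta Jr}$. The joint probability of ${\cal E}$ and of $\partial Y$ being broken is thus at most $e^{-\beta Jr}$, and
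\begin{equation}
[\langle{\bf 1}_{s_i\ne s_j}\rangle]\le P({\cal E}^c)+\sum_{r\ge1}e^{(C-\beta J)r}. \label{pei}
\end{equation}

To bound $P({\cal E}^c)$, let $Y_l$ be the union of the dyadic cubes of side $2^l$ that are at least half filled by $Y$. Then $Y_0=Y$, and $Y_n$ is empty or the whole torus. If $Q$ is such a cube or a union of two adjacent ones, the isoperimetric inequality bounds $\min(|Q\cap Y|,|Q\setminus Y|)$ by $C2^l$ times the number of bonds of $\partial Y$ in $Q$. It follows that $|Y_l\triangle Y_{l+1}|\le C2^lr$, and that $Y_l$ has at most $q_l=Cr2^{-(d-1)l}$ boundary faces. Once $q_l<1$ we have $F^{Y_l}=F$. Each boundary face separates two cubes, at least one of which is visited by the walk. The faces can therefore be specified by their orientations and by at most $q_l$ displacements of total length at most $Cr$. For $q_l\ge1$ this leaves at most $\exp\{C(l+1)q_l\}$ possible pairs $(Y_l,Y_{l+1})$.

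Given the fields outside $Y\triangle Y'$, the difference $F^Y-F^{Y'}$ has mean zero, and its derivative in each remaining $z_k$ is at most $2h$ in absolute value. By Gaussian concentration it exceeds $x$ in absolute value with probability at most $2\exp\{-x^2/(8h^2|Y\triangle Y'|)\}$. At level $l$ we take $x=Jr/\{2(l+1)^2\}$, so that the sum over levels is less than $Jr$. Then
\begin{equation}
P({\cal E}^c)\le2\sum_{r\ge1}\ \sum_{l:\,q_l\ge1}
\exp\Big\{\frac{r}{2^l}\Big(\frac{C(l+1)}{2^{(d-2)l}}-\frac{J^2}{Ch^2(l+1)^4}\Big)\Big\}.
\end{equation}
For $d\ge3$ and small $h/J$, the negative term is at least twice the positive one for all $l$. Also $q_l\ge1$ implies $2^l\le C\sqrt r$. Each summand is thus at most $\exp\{-J^2r^{1/3}/(Ch^2)\}$, and there are at most $C\ln(r+1)$ of them for each $r$. For small $k_BT/J$ and $h/J$ the right hand side of (\ref{pei}) is therefore below $1/4$, uniformly in $L$, $i$ and $j$. This proves (\ref{per}).

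In summary, sample-to-sample noise does identify the ordered phase of the RFIM exactly, provided the right statistic is used. The skewness of the free energy detects long range order for periodic, free and wired boundaries, with bounds valid at every size. With wired boundaries, the noise in the susceptibility yields the order parameter itself, $m_*^2=\frac32\lim R$. The proofs use the Gaussian form of the field distribution. For periodic and free boundaries we have not shown that long range order is present wherever $m_*>0$, nor that the bound in (\ref{R}) is attained in the ordered phase.

\begin{thebibliography}{99}
\bibitem{dsy93} I. Dayan, M. Schwartz and A. P. Young, J. Phys. A {\bf 26}, 3093 (1993).
\bibitem{wd95} S. Wiseman and E. Domany, Phys. Rev. E {\bf 52}, 3469 (1995).
\bibitem{ah96} A. Aharony and A. B. Harris, Phys. Rev. Lett. {\bf 77}, 3700 (1996).
\bibitem{es06} A. Efrat and M. Schwartz, arXiv:cond-mat/0608435.
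\bibitem{wa90} J. Wehr and M. Aizenman, J. Stat. Phys. {\bf 60}, 287 (1990).
\bibitem{c19} S. Chatterjee, J. Stat. Phys. {\bf 175}, 185 (2019); arXiv:1710.09013.
\bibitem{c15} S. Chatterjee, Commun. Math. Phys. {\bf 337}, 93 (2015); arXiv:1404.7178.
\bibitem{aw90} M. Aizenman and J. Wehr, Commun. Math. Phys. {\bf 130}, 489 (1990).
\bibitem{i85} J. Z. Imbrie, Commun. Math. Phys. {\bf 98}, 145 (1985).
\bibitem{bk88} J. Bricmont and A. Kupiainen, Commun. Math. Phys. {\bf 116}, 539 (1988).
\bibitem{dz21} J. Ding and Z. Zhuang, arXiv:2110.04531.
\bibitem{dlx22} J. Ding, Y. Liu and A. Xia, arXiv:2209.13998.
\bibitem{ss85} M. Schwartz and A. Soffer, Phys. Rev. Lett. {\bf 55}, 2499 (1985).
\bibitem{is20} C. Itoi and Y. Sakamoto, arXiv:2003.03902.
\bibitem{p04} D. Panchenko, arXiv:math/0412463.
\bibitem{ch23} W.-K. Chen, arXiv:2311.08351.
\bibitem{f86} D. S. Fisher, Phys. Rev. Lett. {\bf 56}, 416 (1986).
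\bibitem{vbl08} R. L. C. Vink, K. Binder and H. L\"owen, arXiv:0804.1967.
\bibitem{ap88} J. M. G. Amaro de Matos and J. F. Perez, Europhys. Lett. {\bf 5}, 277 (1988).
\bibitem{fkg71} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, Commun. Math. Phys. {\bf 22}, 89 (1971).
\bibitem{krz10} F. Krzakala, F. Ricci-Tersenghi and L. Zdeborov\'a, Phys. Rev. Lett. {\bf 104}, 207208 (2010).
\bibitem{e18} R. Eldan, Geom. Funct. Anal. {\bf 28}, 1548 (2018).
\bibitem{n80} C. M. Newman, Commun. Math. Phys. {\bf 74}, 119 (1980).
\bibitem{c09} S. Chatterjee, Probab. Theory Relat. Fields {\bf 143}, 1 (2009).
\bibitem{np12} I. Nourdin and G. Peccati, {\it Normal Approximations with Malliavin Calculus} (Cambridge University Press, 2012), Chap.~3.
\bibitem{ffs84} D. S. Fisher, J. Fr\"ohlich and T. Spencer, J. Stat. Phys. {\bf 34}, 863 (1984).
\end{thebibliography}

\end{document}
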